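\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\I}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\hG}{\widehat G}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\begin{document}

\title[Polynomial Generation of the Johnson Filtration]
{Polynomial Generation and Entropy of the Johnson Filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Torelli group of a surface of genus $g$ is generated by a cubic number of elements. The higher terms of its Johnson filtration are known to be finitely generated in large genus, but the published proofs give no polynomial bound on the number of generators.

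We show that each term of the Johnson filtration, and of the lower central series of the Torelli group, of a surface with one boundary component is generated by its subgroups on the standard subsurfaces with a bounded number of handles. The number of generators therefore grows polynomially in $g$, for closed surfaces as well. It follows that the logarithm of the minimal growth rate of each term has order $\log g$. The proof is a peak reduction for chord diagrams, in which Ramsey's theorem and an identity among tensors produce large commuting families of mapping classes.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_{g,b}$ be a compact oriented surface of genus $g\geq 3$ with $b\leq 1$ boundary components, and let $\pi$ be its fundamental group. Write $\gamma_1\Gamma=\Gamma$ and $\gamma_{k+1}\Gamma=[\Gamma,\gamma_k\Gamma]$ for the lower central series of a group $\Gamma$. The $k$th term $\I_{g,b}(k)$ of the \emph{Johnson filtration} is the kernel of the action of the mapping class group on $\pi/\gamma_{k+1}\pi$ (an outer action if $b=0$). The first term is the \emph{Torelli group} $\I_{g,b}$, and $\gamma_k\I_{g,b}\subset\I_{g,b}(k)$.

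Johnson \cite{johnson1} proved that the Torelli group is finitely generated, and Putman \cite{putman} reduced the number of generators from exponential to cubic in $g$. For the higher terms, Church and Putman \cite{cp} showed that $\I_{g,1}(k)$ is generated by elements supported on subsurfaces of genus bounded in terms of $k$, where infinitely many subsurfaces are allowed. Finite generation in large genus was proved by Ershov and He \cite{eh} for $k=2$ and by Church, Ershov and Putman \cite{cep} for all $k$. Ershov and Franz \cite{ef} made the case $k=2$ effective. None of these results bounds the number of generators by a polynomial in $g$ for any $k\geq2$.

It is natural to ask whether Putman's theorem extends to the whole filtration. A closely related problem of Farb \cite{farb} concerns the \emph{entropy}
$$\ent(\Gamma)=\inf_X\ \lim_{r\to\infty}\tfrac1r\log|B_X(r)|,$$
where $X$ runs over the finite generating sets of $\Gamma$ and $B_X(r)$ is the ball of radius $r$. He asks for its asymptotic behavior for the Torelli group and the terms of its Johnson filtration.

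We prove (in Theorem \ref{thm:main}) that for each $k$ there is a number $D$ such that $\I_{g,1}(k)$ is generated by its subgroups on the $\binom gD$ standard subsurfaces of genus $D$, and likewise for $\gamma_k\I_{g,1}$. Consequently, for large $g$, every subgroup of $\I_{g,b}$ containing $\gamma_k\I_{g,b}$ is generated by $g^{C_k}$ elements (Corollary \ref{cor:poly}), and
$$k\log(g-1)\ \leq\ \ent(\I_{g,b}(k))\ \leq\ (C_k+1)\log g$$
(Corollary \ref{cor:ent}), where $C_k$ depends only on $k$.

The proof descends the filtration one abelian quotient at a time and pushes paths in a Cayley graph by commuting elements. This general strategy is that of Bieri, Neumann and Strebel \cite{bns}, as used in \cite{eh,cep}, and the use of the Noetherian property of FI-modules is taken from \cite{cp}. The quantity to be reduced here, however, is the number of terms in a tensor, and there need be no commuting elements which reduce it. We replace one push by a sequence of pushes, each by a commuting family (see Lemma \ref{lem:split}). For the induction to close, the statement must be proved for arbitrary chord diagrams and not only for the standard one.

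Our argument gives no useful value of $D$ or $C_k$. Thus, it determines the order of the entropy in $g$ for each $k$, but for the dependence on $k$, about which Farb also asks, it gives only the linear lower bound above.

\section{Chord Diagrams and Local Generation}

Unless stated otherwise, a \emph{surface} $Y$ is compact, connected and oriented, with one boundary component and genus at least three. We write $\I(Y)$ for its Torelli group, $H(Y)=H_1(Y;\bZ)$, and $\ip{\cdot}{\cdot}$ for the intersection pairing. The mapping class group of a subsurface is regarded as a subgroup by extending by the identity. An \emph{arc system} is a collection of disjoint properly embedded arcs with connected complement.

We shall use three forms of the change of coordinates principle, cf.\ \cite{fm}.
\begin{enumerate}
\item[(S1)] If $Y$ has genus $g\geq r$, then any pairing of $2r$ points of $\partial Y$ is realized by an arc system, unique up to a homeomorphism fixing $\partial Y$. Its complement has genus at least $g-r$.
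\item[(S2)] Any $r$ classes in $H(Y)$ lie in a unimodular sublattice of rank at most $2r$. If $g\geq3r$, then two $r$-tuples which extend to bases and have the same intersection matrix differ by a mapping class.
\item[(S3)] If $F$ is compact, connected and oriented, with any number of boundary components, then every unimodular sublattice of $H_1(F;\bZ)$ is the homology of a subsurface with one boundary component.
\end{enumerate}
For (S1), the pairing determines a neighborhood of the boundary and the arcs, to which one attaches a connected surface of the right Euler characteristic. For the second part of (S2), choose dual classes for each tuple and make them pairwise orthogonal by adding classes from a unimodular complement; this gives two isometric unimodular sublattices. For (S3), realize the image of the sublattice in the capped surface, and then use that pushing a boundary component $\partial$ along a loop $c$ acts by $v\mapsto v\pm\ip vc\partial$.

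A \emph{chord diagram} on a surface $\Sigma$ of genus $g$ is a decomposition into a disk and $2g$ bands. Each band has two \emph{feet} on the boundary of the disk, and the bands give a basis of $H(\Sigma)$. A \emph{reservoir} of size $w\geq3$ is a set of bands $a_1,b_1,\ldots,a_w,b_w$ whose feet occur consecutively in the order $a_1b_1a_1b_1\cdots a_wb_wa_wb_w$, oriented so that $\ip{a_i}{b_i}=1$. The other bands are called \emph{chords}. Their feet are linearly ordered, and we orient each chord from its first foot to its second. Chords are orthogonal to the reservoir and have pairwise intersection numbers $0$ or $\pm1$.

For a set $J$ of chords, let $\Sigma_J$ be the union of the disk, the reservoir and the chords of $J$. Call $J$ \emph{complete} if $\Sigma_J$ has one boundary component, i.e., if the intersection matrix of $J$ is nonsingular.

\begin{lemma}\label{lem:complete}
If $J\subset J''$ and $J''$ is complete, then there is a complete set $J'$ with $J\subset J'\subset J''$ and $|J'|\leq2|J|$.
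\end{lemma}
\begin{proof}
There are at most $|J|+1$ components of $\partial\Sigma_J$. If there is more than one, then some chord of $J''$ joins two of them, since $\partial\Sigma_{J''}$ is connected. Add this chord and repeat.
\end{proof}

We call $J'$ a \emph{completion} of $J$.

\begin{definition}
A \emph{natural subgroup} $G$ assigns to each surface $Y$ a subgroup $G(Y)\subset\I(Y)$ so that every orientation-preserving embedding $Y\to Y'$ carries $G(Y)$ into $G(Y')$. \emph{Natural submodules} of $H^{\otimes s}$ are defined in the same way. A natural subgroup or submodule $G$ is \emph{$(d,w)$-local} if for every chord diagram on a surface $\Sigma$ with a reservoir of size $w$, the group $G(\Sigma)$ is generated by the groups $G(\Sigma_J)$ with $J$ complete and $|J|\leq d$. It is \emph{local} if this holds for some $d$ and $w$.
\end{definition}

The property persists when $d$ or $w$ is increased, since the surplus handles of a reservoir may be regarded as chords.

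\begin{lemma}\label{lem:arcs}
Let $G$ be a $(d,w)$-local natural subgroup, and consider a system of $r$ arcs in a surface $Y$ of genus at least $r+w$. Then $G(Y)$ is generated by elements whose supports each meet at most $d$ of the arcs.
\end{lemma}
\begin{proof}
By (S1), $Y$ is a boundary connected sum of a surface of genus $w$ and a surface containing the arcs. In the latter, extend the arcs to an arc system with complement a disk. We obtain a chord diagram on $Y$ with a reservoir of size $w$ in which each given arc is the cocore of a chord, and $\Sigma_J$ misses the cocores of the chords outside $J$.
\end{proof}

\section{The Torelli Group}

A \emph{handle} is an embedded one-holed torus. We rely on the following result of Church and Putman \cite[Proposition 4.5]{cp}: if $h_1,\ldots,h_g$ are disjoint handles in a surface $\Sigma$ of genus $g$, then $\I(\Sigma)$ is generated by subgroups $\I(Y)$, where each $Y$ has genus three and one boundary component and contains three of the $h_i$.

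The \emph{pushing group} of a handle $h$ is generated by the twist about $\partial h$ and the maps dragging $h$ along loops in $\Sigma/h$. It lies in $\I(\Sigma)$.

\begin{lemma}\label{lem:fourteen}
For any system of $14$ arcs in a surface $\Sigma$ of genus at least $300$, the group $\I(\Sigma)$ is generated by elements whose supports each meet at most six of the arcs.
\end{lemma}
\begin{proof}
Draw $14$ straight arcs in general position in a disk, with the given pairing of endpoints. There are at most $91$ crossings, which cut the arcs into at most $196$ segments. At each crossing, insert a handle in which the two strands are disjoint. On each segment, insert a handle which the strand does not separate. Add handles away from the arcs to reach the genus of $\Sigma$. The arcs now have connected complement, so by (S1) we may identify this model with the given system. Thus, $\Sigma$ has a full collection of disjoint handles $h_i$, each meeting at most two arcs.

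Let $M$ be the subgroup generated by the elements in the statement. The arcs missing $h_i$ form an arc system in $\Sigma/h_i$, so $\pi_1(\Sigma/h_i)$ is generated by loops which each meet at most one of these arcs. Hence $M$ contains the pushing group of $h_i$. Furthermore, any three handles lie in a subsurface $Y$ of genus three with one boundary component which avoids all the arcs that they avoid, and $\I(Y)\subset M$.

Let $Y'$ be any other genus three subsurface with one boundary component containing these three handles. Collapsing the handles turns $Y$ and $Y'$ into two disks containing the same three points, and these disks differ by a pure surface braid. Such a braid is a product of pushes of single points, so $Y'=f(Y)$ with $f\in M$. Therefore $\I(Y')\subset M$, and $M=\I(\Sigma)$ by the result of Church and Putman.
\end{proof}

\begin{proposition}\label{prop:torelli}
The Torelli group is local.
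\end{proposition}
\begin{proof}
Consider a chord diagram on $\Sigma$ of genus at least $300$. The cocores of the bands form a basis of $H_1(\Sigma,\partial\Sigma)\cong H(\Sigma)$, in which two elements pair nontrivially exactly when their endpoints alternate on $\partial\Sigma$. The Pfaffian of this basis is nonzero, so the cocores can be matched in alternating pairs. Apply Lemma \ref{lem:fourteen} to seven pairs. Each resulting generator misses both arcs of some pair, and deleting the corresponding two bands leaves a surface with one boundary component. By induction, $\I(\Sigma)$ is generated by the Torelli groups of subdiagrams with one boundary component and at most $600$ bands. The chords of such a subdiagram form a complete set.
\end{proof}

\section{Natural Submodules}

\begin{proposition}\label{prop:module}
Every natural submodule $K$ of $H^{\otimes s}$ is local.
\end{proposition}
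\begin{proof}
Since mapping classes realize all symplectic automorphisms, $K$ is preserved by all symplectic embeddings of homology lattices. In particular, it defines a submodule of the finitely generated FI-module $n\mapsto((\bZ^2)^{\oplus n})^{\otimes s}$, taken to be zero for $n<3$. Submodules of finitely generated FI-modules over $\bZ$ are finitely generated \cite{cefn}. Hence there is $n\geq3$ such that $K(\Sigma)$ is spanned by the elements $f\ell$, where $f\in Sp(H(\Sigma))$ and $\ell\in K(Y_0)$ for a fixed subsurface $Y_0$ of genus $n$.

Take a reservoir of size $5n$ containing $Y_0$. By (S2), there is a unimodular sublattice of rank $2n$ orthogonal to both $H(Y_0)$ and $fH(Y_0)$. Exchanging two orthogonal unimodular sublattices of rank $2n$, with given symplectic bases, takes a number of transvections depending only on $n$. Two such exchanges give
$$f\ell=T_{x_1}^{\pm1}\cdots T_{x_q}^{\pm1}\ell,\qquad T_x(v)=v+\ip vx x,$$
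with $q$ depending only on $n$. The right side is a polynomial of degree at most $2qs$ in the coordinates of the $x_i$. By inclusion and exclusion, it is an integer combination of the values obtained by setting to zero the coordinates on all chords outside a set $J$ with $|J|\leq2qs$. Such a value lies in $K(\Sigma_{J'})$ for a completion $J'$ of $J$.
\end{proof}

\begin{definition}
A pair $N\subset G$ of natural subgroups is a \emph{tensor step} if for some $s\geq0$ there are surjective homomorphisms
$$\mu\colon H(Y)^{\otimes s}\to G(Y)/N(Y)$$
which commute with embeddings.
\end{definition}

\begin{lemma}\label{lem:chain}
For each $k$, there is a chain $\I=G_0\supset G_1\supset\cdots\supset G_n=\gamma_k\I$ of tensor steps.
\end{lemma}
\begin{proof}
By Johnson's calculation \cite{johnson3}, the abelianization of $\I(Y)$ is naturally an extension of $\Lambda^3H(Y)$ by the space of Boolean polynomials of degree at most two. It thus has a natural filtration with quotients $\Lambda^3H$, $\Lambda^2(H/2)$, $H/2$ and $\bZ/2$, each a natural quotient of a tensor power of $H$. The existence of a finite filtration of this kind passes to tensor products and to natural quotients. Finally, $\gamma_j\I/\gamma_{j+1}\I$ is a natural quotient of the $j$th tensor power of the abelianization.
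\end{proof}

\section{Peak Reduction}

This section is devoted to the proof of the following

\begin{theorem}\label{thm:step}
If $N\subset G$ is a tensor step and $G$ is local, then $N$ is local.
\end{theorem}

\subsection{Labels and paths}

Let $K=\ker\mu$. By Proposition \ref{prop:module}, we may choose $d>6s$ and $w$ so that both $G$ and $K$ are $(d,w)$-local. Set
$$T=6^s\bigl(3+2\lceil\log_2m\rceil\bigr)^{\binom s2},\qquad B=T(s+3)^s+1,$$
and fix $m$ so large that
\begin{equation}\label{eq:m}
1+15dTB\leq m/10.
\end{equation}
Fix a size $\rho\geq w+m(4s+6)$ for the reservoir, large enough for it to contain $s^2+3s$ disjoint sets of $m$ handles, which we call \emph{rooms}. Consider any chord diagram on a surface $\Sigma$ with such a reservoir. None of the constants below depends on $\Sigma$ or the diagram.

A \emph{letter} is the class of a band, or a nonzero sum $\sum\epsilon_ib_i$ over one room with $\epsilon_i\in\{0,\pm1\}$. Any two letters have intersection number $0$ or $\pm1$. A \emph{monomial} is an $s$-tuple of letters, whose positions are called \emph{slots}. Let $A$ be the free abelian group on the monomials, let $\ev\colon A\to H(\Sigma)^{\otimes s}$ be the evident map, and let $A_J$ be spanned by the monomials all of whose chords lie in $J$. For $\alpha\in A$, let $|\alpha|$ be the number of monomials with nonzero coefficient. For complete $J$, define
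$$\hG_J=\{(x,\alpha)\in G(\Sigma_J)\times A_J:\ \mu(\ev\alpha)=xN(\Sigma_J)\},$$
and omit the subscript when $J$ is the set of all chords. Both projections from $\hG_J$ are onto. The second coordinate $\alpha(v)$ of $v\in\hG$ is its \emph{label}, and $|\alpha(v)|$ is its \emph{height}. The elements of $\hG_J$ with label zero form the group $N(\Sigma_J)$.

\begin{lemma}\label{lem:gen}
For complete $J'$, the group $\hG_{J'}$ is generated by the $\hG_J$ with $J\subset J'$ complete and $|J|\leq d$.
\end{lemma}
\begin{proof}
Since $G$ is local, it suffices to obtain the elements $(1,\alpha)$ with $\ev\alpha\in K(\Sigma_{J'})$. Since $K$ is local, we may then assume that $\ev\alpha=0$. In this case, $\alpha$ is a combination of differences between a monomial and its expansion in the basis of bands. Each difference involves at most $s$ chords, and Lemma \ref{lem:complete} applies.
\end{proof}

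A \emph{path} is a sequence $v_0,\ldots,v_n$ in $\hG$ in which each \emph{step} $v_{i-1}^{-1}v_i$ lies in some $\hG_J$ with $|J|\leq d$; trivial steps are allowed. Let $Q$ be a bound for the rank of $A_J$ when $|J|\leq3d$, and put
$$L=(T+2)Q.$$

\subsection{Homogeneous families}

In this subsection and the next, $s\geq1$.

\begin{definition}
A \emph{homogeneous family} consists of $mL$ distinct monomials $x_{j,l}=(x_{j,l,\sigma})_{\sigma=1}^s$, for $1\leq j\leq m$ and $1\leq l\leq L$, a complete set $C$ of at most $2s$ chords, and disjoint subsets $I_1,\ldots,I_m$ of $\partial\Sigma_C$, each a union of at most $2s$ closed intervals, such that every slot $\sigma$ is of one of two kinds:
\begin{itemize}
\item {\bf (fixed)} $x_{j,l,\sigma}$ is independent of $j$ and $l$, and is a letter of the reservoir or a chord of $C$;
\item {\bf (moving)} all $x_{j,l,\sigma}$ are chords outside $C$, and for each $j$, their first feet lie in one interval of $I_j$, as do their second feet.
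\end{itemize}
We call $j$ the \emph{color} of $x_{j,l}$.
\end{definition}

For a moving slot, $x_{j,l,\sigma}-x_{j,1,\sigma}$ is carried by these two bands together with $I_j$. It is therefore orthogonal to $H(\Sigma_C)$ and to all letters of the other colors. In particular, for $j\neq j'$, the number $\ip{x_{j,l,\sigma}}{x_{j',l',\tau}}$ does not depend on $l$ or $l'$.

\begin{lemma}\label{lem:ramsey}
There is a constant $c_1$ such that any $c_1$ distinct monomials contain a homogeneous family.
\end{lemma}
\begin{proof}
By the pigeonhole principle, we may assume that the monomials have the same reservoir letters in the same slots. By Ramsey's theorem, we find a sequence of $(m+4s)L$ of them in which the relative order of the feet of an earlier and a later monomial, including coincidences, is always the same. In each slot, the letters are then all equal or all distinct, and there is at least one slot of the second kind. Let $C$ be a completion of the set of chords in slots of the first kind.

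Cut the sequence into consecutive blocks of length $L$. For each block and each slot of the second kind, take the smallest interval containing the first feet, and likewise for the second feet. By homogeneity, all the feet defining an interval of one block lie on the same side of all those defining an interval of another, so these intervals are disjoint. At most $4s$ blocks have an interval containing a foot of $C$. We keep $m$ of the others.
\end{proof}

The point of the next lemma is that $T$ is much smaller than $m$.

\begin{lemma}\label{lem:split}
Given a homogeneous family, there are classes $y^t_{j,l,\sigma}\in H(\Sigma)$, for $1\leq t\leq T$, such that:
\begin{enumerate}
\item[(i)] $\ev x_{j,l}=\sum_t\pm\,y^t_{j,l,1}\otimes\cdots\otimes y^t_{j,l,s}$;
\item[(ii)] $y^t_{j,l,\sigma}=\epsilon^t_\sigma x_{j,l,\sigma}+p^t_{j,\sigma}$, where $\epsilon^t_\sigma\in\{0,1\}$ and $p^t_{j,\sigma}$ is a signed sum of at most $s+2$ reservoir letters;
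\item[(iii)] for each $t$, classes of different colors are orthogonal;
\item[(iv)] there are reservoir classes $b_{j,\sigma}$ with $\ip{y^t_{j,l,\sigma}}{b_{j',\sigma'}}=\delta_{jj'}\delta_{\sigma\sigma'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We perform a sequence of splittings, each applied to all the terms obtained so far. Each splitting uses a room of its own, not used by the fixed letters, whose handles we denote by $a_j,b_j$ for $1\leq j\leq m$. We suppress $l$, on which none of the coefficients will depend.

First, for each slot, let $x_j$ be its entry in color $j$ and set $\beta_j=-\sum_{i<j}\ip{x_i}{x_j}b_i$. Split
$$x_j=(x_j+a_j+\beta_j)-a_j-\beta_j.$$
In each of these three terms, the entries of different colors are orthogonal.

Second, for each pair of slots, let $x_j$ and $y_j$ be their current entries and set $\beta_j=\sum_{i\neq j}\ip{x_i}{y_j}b_i$. No room has yet been used in both slots, so the coefficients are $0$ or $\pm1$. Split
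$$x_j\otimes y_j=(x_j+a_j)\otimes(y_j-\beta_j)+x_j\otimes\beta_j-a_j\otimes y_j+a_j\otimes\beta_j.$$
In each of the first three terms, the first entry of color $i$ is orthogonal to the second entry of color $j\neq i$. To treat the last term, encode the colors by distinct binary strings of length $\lceil\log_2m\rceil$. If the $\nu$th digit of $j$ is $\eta$, let $a_j^{\nu,\eta}=a_j$, and let $\beta_j^{\nu,\eta}$ be the part of $\beta_j$ on those $i$ which first differ from $j$ in the $\nu$th digit. Otherwise, let both be zero. Then
$$a_j\otimes\beta_j=\sum_{\nu,\eta}a_j^{\nu,\eta}\otimes\beta_j^{\nu,\eta},\qquad\ip{a_i^{\nu,\eta}}{\beta_j^{\nu,\eta}}=0.$$
This gives $3+2\lceil\log_2m\rceil$ terms. In each one, an old entry is kept in all colors or dropped in all colors, and only $a$'s of the new room are added in the first slot and only $b$'s in the second. The orthogonality already achieved is therefore preserved.

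Third, for each slot, split its current entry as $x_j=(x_j+a_j)-a_j$. The $b_j$ of these last rooms give (iv). There are $T$ terms altogether, and each slot has gained at most $2+(s-1)+1$ letters.
\end{proof}

We next turn orthogonality into disjointness.

\begin{lemma}\label{lem:realize}
For each $t$, there is an arc system $\cA_1\sqcup\cdots\sqcup\cA_m$ in $\Sigma_C$, where $\cA_j$ consists of at most $4s+6$ arcs with endpoints in $I_j$, with the following property. Let $F_{j,l}$ be the union of a regular neighborhood $\Gamma_j$ of $I_j\cup\cA_j$ in $\Sigma_C$ with the moving chords of $x_{j,l}$. Then $F_{j,l}$ contains a surface $R_{j,l}$ whose homology contains $y^t_{j,l,1},\ldots,y^t_{j,l,s}$.
\end{lemma}
\begin{proof}
By (S1), choose an arc system in which $\cA_j$ joins one component of $I_j$ to each of the others and also has $s+3$ alternating pairs of arcs with consecutive endpoints. Then $\Gamma_j$ is a surface of genus $s+3$. Let $u_{j,\sigma},u'_{j,\sigma}$, for $\sigma\leq s+3$, be a symplectic basis of $H(\Gamma_j)$.

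If $\sigma$ is moving and $\epsilon^t_\sigma=1$, let $\lambda_{j,l,\sigma}\in H_1(F_{j,l})$ be the class which runs once along the chord $x_{j,l,\sigma}$, closes up in $\Gamma_j$, and is orthogonal to $H(\Gamma_j)$. Otherwise, let $\lambda_{j,l,\sigma}=0$. Put
$$y'_{j,l,\sigma}=\lambda_{j,l,\sigma}+u_{j,\sigma}+\sum_{\tau<\sigma}n_{j,\tau,\sigma}u'_{j,\tau},$$
with the integers chosen so that $(y'_{j,1,\sigma})_\sigma$ and $(y^t_{j,1,\sigma})_\sigma$ have the same intersection matrix. Note that $y'_{j,l,\sigma}-y^t_{j,l,\sigma}$ lies in $H(\Sigma_C)$ and is independent of $l$.

In both of the $ms$-tuples $(y'_{j,1,\sigma})$ and $(y^t_{j,1,\sigma})$, different colors are orthogonal, so the tuples have the same intersection matrix. They have the same projection to $H(\Sigma_C)^\perp$, so their projections to $H(\Sigma_C)$ also have the same intersection matrix. These projections extend to bases, as they have the dual classes $u'_{j,\sigma}$ and $b_{j,\sigma}$. By (S2), a mapping class of $\Sigma_C$ carries $y'_{j,l,\sigma}$ to $y^t_{j,l,\sigma}$ for $l=1$, and hence for all $l$. After applying it to the arcs, we may assume that $y'=y^t$.

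The classes $y^t_{j,l,\sigma},u'_{j,\sigma}$ for $\sigma\leq s$, together with $u_{j,\sigma},u'_{j,\sigma}$ for $\sigma>s$, span a unimodular sublattice of $H_1(F_{j,l})$. Now (S3) provides $R_{j,l}$.
\end{proof}

\subsection{Pushing a path}

\begin{lemma}\label{lem:push}
Given a homogeneous family and integers $n_{j,l}$, put $\zeta_j=\sum_ln_{j,l}x_{j,l}\in A$. Let $v_0,\ldots,v_n$ be a path, and let $S_1,\ldots,S_n$ be sets of colors such that $S_1=S_n=\emptyset$ and consecutive sets differ by at most one element. Then there is a path from $v_0$ to $v_n$ each of whose vertices $v$ satisfies
\begin{equation}\label{eq:push}
\Bigl|\alpha(v)-\alpha(v_i)+\sum_{j\in S_i}\zeta_j\Bigr|\leq\frac{mL}{10}
\end{equation}
for some $i$, and for each $i$ some vertex satisfies \eqref{eq:push}. The labels of its steps involve at most $3d(n+mL)$ chords in all.
\end{lemma}
\begin{proof}
Let $J_{j,l}$ be a completion of the union of $C$ and the chords of $x_{j,l}$, so that $|J_{j,l}|\leq6s$. Expanding Lemma \ref{lem:split}(i) in letters, write
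$$n_{j,l}x_{j,l}=\sum_t\zeta^t_{j,l},\qquad\zeta^t_{j,l}\in A_{J_{j,l}},\qquad\ev\zeta^t_{j,l}=\pm n_{j,l}\,y^t_{j,l,1}\otimes\cdots\otimes y^t_{j,l,s},$$
where any discrepancy in $\ker\ev$ is absorbed in the last summand. For fixed $j$ and $l$, at most $B$ monomials occur here. By Lemma \ref{lem:realize} and the naturality of $\mu$, there is $z^t_{j,l}\in\hG_{J_{j,l}}$ with label $\zeta^t_{j,l}$ whose mapping class is supported in the surface $R_{j,l}$ for this $t$. Set $Z^t_j=\prod_lz^t_{j,l}$. For fixed $t$, the elements $Z^t_1,\ldots,Z^t_m$ have disjoint supports and so commute. Write $Z^t(S)=\prod_{j\in S}(Z^t_j)^{-1}$.

During the construction, we allow as a step any element of $\hG_J$ with $J\supset C$ complete and $|J|\leq3d$. The original steps qualify by Lemma \ref{lem:complete}.

We claim that for each $t$, such a step is a product of elements of the same $\hG_J$, each commuting with all but at most $7d$ of the $Z^t_j$. Indeed, for at most $6d$ colors does $I_j$ contain a foot of $J$. For the other colors, the arcs $\cA_j$ together form an arc system in $\Sigma_J$, and the moving chords lie outside $\Sigma_J$. By Lemma \ref{lem:arcs} and the choice of $\rho$, the mapping class of the step is a product of elements of $G(\Sigma_J)$, each of which misses $\cA_j$ for all but $d$ of these colors. An element missing $\cA_j$ has support disjoint from all the $F_{j,l}$ once $\Gamma_j$ is thin enough. Lift the factors to $\hG_J$, adjusting the label of the last one to get the right product. This proves the claim.

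We now modify the path in $T$ stages. Every step $e$ will carry an index $i$ and a set $S(e)\subset S_i$, and consecutive steps will have equal or adjacent indices and nested sets. Initially, the $i$th step has index $i$ and set $S_i$. At stage $t$, do the following.
\begin{enumerate}
\item Subdivide each step $e$ by the claim. Give each factor $f$ the index of $e$, and let $S(f)$ consist of those $j\in S(e)$ for which $Z^t_j$ commutes with $f$.
\item Multiply both endpoints of $f$ on the right by $Z^t(S(f))$. They still differ by $f$.
\item If consecutive factors $f,f'$ met at $v$, put $S=S(f)\cap S(f')$. Join $vZ^t(S(f))$ to $vZ^t(S)$, and this to $vZ^t(S(f'))$, by steps $(z^t_{j,l})^{\pm1}$, one color at a time. These steps receive the set $S$, and the index of $f$ or of $f'$ respectively.
\end{enumerate}
Consecutive sets remain nested. The first and last steps always carry the empty set, so the endpoints of the path do not move.

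Every new set is obtained by deleting at most $14d$ colors from the set of an old step with an equal or adjacent index; in (3), we use here that the old sets were nested. Hence after $t$ stages,
$$|S_i\setminus S(e)|\leq(14d+1)t.$$
By induction on $t$, the label of either endpoint of a step $e$ with index $i$ has the form
$$\alpha(v_i)-\sum_{j\in S_i}\sum_l\xi_{j,l}+\omega.$$
Here $\xi_{j,l}$ is the sum of some of $\zeta^1_{j,l},\ldots,\zeta^t_{j,l}$, and of all of them if $j\in S(e)$, while $\omega$ is a sum of at most $t+1$ elements of groups $A_J$ with $|J|\leq3d$. One summand of $\omega$ is present at the start, and one is added by each subdivision.

After stage $T$, subdivide once more by Lemma \ref{lem:gen} to obtain a path in the original sense. The colors in $S(e)$ now contribute exactly $-\zeta_j$, so the left side of \eqref{eq:push} is at most
$$(T+2)Q+15dT\cdot LB\leq mL/10$$
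by \eqref{eq:m}. Every index still occurs. Finally, each step lies in $\hG_J$ for one of the $n$ original sets $J$ or one of the $mL$ sets $J_{j,l}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:step}}

Put $U=mL$. Let $Q'$ be a bound for the rank of $A_J$ when $|J|\leq6d(2m+1+U)+d$, and set $c_0=c_1+Q'$ and $c_2=c_0+Q+U$. Call a vertex \emph{high} if its height is at least $c_0$. (If $s=0$, then all heights are at most one; take $c_2=1$ and pass to the last paragraph.)

Let $x\in N(\Sigma)$. By Lemma \ref{lem:gen}, there is a path from the identity to $(x,0)$. Choose one whose maximal height $c$ is least, and suppose that $c>c_2$.

For each high vertex $v$, choose a homogeneous family among the monomials of $\alpha(v)$, and let the $n_{j,l}$ be their coefficients. Apply Lemma \ref{lem:push} to the constant path at $v$ with $2m+1$ steps, where the sets $S_i$ grow to all $m$ colors and then shrink. An initial part of the result is a path from $v$ to a vertex $v^\flat$. Its heights are at most $|\alpha(v)|+U/10$, and
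$$|\alpha(v^\flat)|\leq c-9U/10.$$

Next, let $u,v$ be consecutive high vertices, and consider the resulting path from $u^\flat$ through $u$ and $v$ to $v^\flat$. Along it, the coefficients of at most $Q'$ monomials change. By Lemma \ref{lem:ramsey}, there is thus a homogeneous family whose coefficients $n_{j,l}$ are constant and nonzero along this path. Add $m$ trivial steps at each end. Let the sets $S_i$ grow along the first $m$ steps, consist of all colors along the old steps, and shrink along the last $m$. Subtracting $\sum_{j\in S_i}\zeta_j$ lowers the height by exactly $L|S_i|$, so it leaves height at most $c-9U/10$ for every $i$. Lemma \ref{lem:push} therefore gives a path from $u^\flat$ to $v^\flat$ with heights at most $c-8U/10$.

Now replace each maximal run $v_p,\ldots,v_q$ of high vertices by the paths just constructed through
$$v_p,\ v_p^\flat,\ v_{p+1}^\flat,\ \ldots,\ v_q^\flat,\ v_q.$$
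The vertices $v_p$ and $v_q$ are adjacent to vertices which are not high, so the first and last of these paths have heights less than $c_0+Q+U/10<c$. All heights are now less than $c$, a contradiction. Thus $c\leq c_2$.

Let $v_0,\ldots,v_n$ be a path from the identity to $(x,0)$ with heights at most $c_2$. For each $i$, choose a complete set $J_i$ with $|J_i|\leq2sc_2$ and an element $r_i\in\hG_{J_i}$ with the same label as $v_i$, taking $r_0=r_n=1$. Then
$$(x,0)=\prod_{i=1}^nr_{i-1}(v_{i-1}^{-1}v_i)r_i^{-1}.$$
Each factor has label zero and lies in $\hG_J$ for a complete set $J$ with $|J|\leq8sc_2+2d$, so it belongs to $N(\Sigma_J)$. Hence $N$ is $(8sc_2+2d,\rho)$-local.\qed

\section{The Johnson Filtration}

The \emph{standard} chord diagram on $\Sigma_{g,1}$ consists of $g$ consecutive handles, and a \emph{standard subsurface} is the union of the disk with some of these handles. The terms of the Johnson filtration and of the lower central series of $\I$ are natural subgroups.

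\begin{theorem}\label{thm:main}
Every natural subgroup $N$ containing $\gamma_k\I$ for some $k$ is local. In particular, there is a number $D$ such that for all $g\geq D$, the group $N(\Sigma_{g,1})$ is generated by the groups $N(Y)$, where $Y$ runs over the standard subsurfaces of genus $D$. This applies to $\I_{g,1}(k)$ and to $\gamma_k\I_{g,1}$.
\end{theorem}
\begin{proof}
Take the chain $G_0\supset\cdots\supset G_n$ of Lemma \ref{lem:chain}. By Proposition \ref{prop:torelli} and Theorem \ref{thm:step}, each $G_i$ is local, and in particular so is $N\cap G_n=G_n$. The preimage under $\mu$ of the image of $N\cap G_i$ in $G_i/G_{i+1}$ is a natural submodule, which is local by Proposition \ref{prop:module}. Hence $N\cap G_i$ is local whenever $N\cap G_{i+1}$ is, and $N$ is local by descending induction. In the standard diagram, complete sets are unions of handles, and the second statement follows.
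\end{proof}

\begin{corollary}\label{cor:poly}
For each $k$, there are $g_k$ and $C_k$ such that for $g\geq g_k$ and $b\leq1$, every subgroup $\Gamma$ of $\I_{g,b}$ containing $\gamma_k\I_{g,b}$ is generated by $g^{C_k}$ elements.
\end{corollary}
\begin{proof}
Church, Ershov and Putman \cite{cep} prove that $\gamma_k\I_{D,1}$ is finitely generated when $D$ is large enough in terms of $k$. We may increase $D$ in Theorem \ref{thm:main}, so $\gamma_k\I_{g,1}$ is generated by a constant times $\binom gD$ elements, as is its quotient $\gamma_k\I_{g,0}$. The Torelli group is generated by $n=42\binom g3$ elements \cite{cp}. The subgroup $\Gamma/\gamma_k\I_{g,b}$ of its nilpotent quotient is therefore generated by $n+n^2+\cdots+n^{k-1}$ elements.
\end{proof}

\begin{corollary}\label{cor:ent}
If $g\geq g_k$, $b\leq1$ and $\gamma_k\I_{g,b}\subset\Gamma\subset\I_{g,b}(k)$, then
$$k\log(g-1)\leq\ent(\Gamma)\leq(C_k+1)\log g.$$
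\end{corollary}
\begin{proof}
The upper bound follows from Corollary \ref{cor:poly}. For the lower bound, we use an observation of Grigorchuk \cite{grigorchuk}. If $\varpi$ is the augmentation ideal of $\bQ[\Gamma]$, then $B_X(r)$ spans $\bQ[\Gamma]/\varpi^{r+1}$ for every finite generating set $X$. Since $(\gamma_i\Gamma/\gamma_{i+1}\Gamma)\otimes\bQ$ embeds in $\varpi^i/\varpi^{i+1}$ by \cite{quillen}, the Hirsch length of $\Gamma/\gamma_{r+1}\Gamma$ is at most $|B_X(r)|$.

Let $a_i,b_i$ now be standard generators of $\pi$. Let $p\colon\pi\to F_g=\langle a_1,\ldots,a_g\rangle$ kill the $b_i$, and let $F=\langle a_1,\ldots,a_{g-1}\rangle$. Pushing the last handle along the generators of $F$ defines a homomorphism $P\colon F\to\I_{g,b}$. With a suitable direction of pushing, $p\circ P(c)$ sends $a_i$ to $a_i$ for $i<g$, and $a_g$ to $ca_gc^{-1}$. An element of $F_g/\gamma_{j+2}F_g$ commuting with $a_1$ and $a_2$ is central, while $[c,a_g]\notin\gamma_{j+2}F_g$ for $c\in\gamma_jF\setminus\gamma_{j+1}F$. For such $c$, we conclude that $P(c)\notin\I_{g,b}(j+1)$.

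Take $j=kr$. Then $P(\gamma_jF)\subset\Gamma$, while $\gamma_{r+1}\Gamma\subset\I_{g,b}(j+1)$ since $[\I_{g,b}(i),\I_{g,b}(i')]\subset\I_{g,b}(i+i')$. Hence $|B_X(r)|$ is at least the rank of $\gamma_jF/\gamma_{j+1}F$, which is asymptotic to $(g-1)^{kr}/kr$ by Witt's formula. Letting $r\to\infty$ gives the lower bound.
\end{proof}

\end{document}
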